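\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\spt}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{On the growth of the homology length spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a closed Finsler surface, let $N(T)$ count the homology classes that are minimized by a single simple closed geodesic of length at most $T$. Massart and Parlier asked whether $N(T)$ always grows quadratically. We show that it does exactly when the stable norm is an $\ell^1$-sum of norms on symplectic planes, and that otherwise it grows at least like $T^4$. For hyperbolic surfaces of genus $g$, outside a closed set of codimension one, $N(T)\sim AT^{2k}$ for an integer $1\le k\le g$. Every such $k$ occurs.
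\end{abstract}
\maketitle

\section{Introduction}
\subsection{The question we take up}

Let $M$ be a closed oriented surface of genus $g\ge2$ with a Finsler metric, always assumed smooth, strongly convex and reversible. Write $H=H_1(M,\R)$, $H_\Z$ for its integer lattice, and $\Int$ for the intersection form. The stable norm $\|h\|$ of $h\in H_\Z$ is the least length of a union of closed curves representing $h$. It extends to a norm on $H$, with unit ball $B$. We call $h\neq0$ \emph{simple} if this least length is attained by one simple closed geodesic, and we study
$$N(T)=\sharp\{h\in H_\Z : h\text{ is simple and }\|h\|\le T\}.$$
Counting lattice points gives $N(T)=O(T^{2g})$.

McShane and Rivin \cite{MR} proved quadratic asymptotics on hyperbolic punctured tori. In higher genus, Massart and Parlier \cite{MP} considered metrics for which each integer class has only one minimizing multicurve. Their main theorem concerns a minimizing multicurve $\Gamma$ with $g-1$ components: the geodesics $\alpha$ for which $\Gamma+\alpha$ is still minimizing have quadratic asymptotics. They obtained the same for $N(T)$ itself on \emph{giraffes}, which are surfaces cut by long thin necks into pieces of genus at most one.

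They asked whether $N(T)$ is quadratic for all metrics \cite[Question 1.1]{MP}. Let $\mathcal F$ be the closure of $\{s\,h/\|h\| : h\text{ simple},\ 0\le s\le1\}$. They conjectured that, under their uniqueness hypothesis, $\mathcal F$ is a rectifiable two-dimensional set whose symplectic area is the limit of $N(T)/T^2$ \cite[Conjecture 1.2]{MP}. (Their count includes iterates of geodesics, which multiplies an asymptotic $AT^d$ by $\zeta(d)$.) Later Montealegre \cite{Mo} found singular flat surfaces with growth $T\log T$, in agreement with the conjecture. We know of no earlier example of superquadratic growth.

\subsection{The answers we obtain}

Say that the stable norm \emph{splits} if there are pairwise $\Int$-orthogonal planes $P_1,\dots,P_g$ with $H_\Z=\bigoplus(P_i\cap H_\Z)$ and $\|\sum p_i\|=\sum\|p_i\|$ for all $p_i\in P_i$. This holds on giraffes. Volumes in a rational subspace of $H$ are normalized by its integer lattice. The first theorem has no genericity hypothesis.

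\begin{theorem}\label{A}
For every Finsler metric on $M$, exactly one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item The stable norm splits. The simple classes are the primitive vectors of the planes $P_i$, so that $\mathcal F=\bigcup(P_i\cap B)$ and
$$N(T)\sim\frac6{\pi^2}\sum_{i=1}^g\operatorname{Area}(P_i\cap B)\,T^2 .$$
\item There is $C>0$ with $N(T)\ge CT^4$ for large $T$, and $\mathcal F$ contains a nonempty open subset of a four-dimensional subspace.
\end{enumerate}
\end{theorem}

So the conjectured conclusion holds exactly when the norm splits. In genus two the order of growth is now known for every metric: it is $T^2$ or $T^4$. For hyperbolic metrics we find the asymptotics in every genus. Let $\mathcal T_g$ be Teichm\"uller space, which has dimension $6g-6$.

\begin{theorem}\label{B}
There is a closed set $\mathcal R\subset\mathcal T_g$ of Hausdorff dimension $6g-7$ such that, on each component $W$ of its complement:
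\begin{enumerate}[label=(\roman*)]
\item every integer class has a unique minimizing multicurve, whose isotopy class is the same for all $X\in W$;
\item there are an integer $k\in\{1,\dots,g\}$ and a continuous function $A\colon W\to(0,\infty)$ such that $N(T)\sim A(X)\,T^{2k}$ for all $X\in W$.
\end{enumerate}
When $k=2$ we have $A(X)=\frac{40}{\pi^4}\operatorname{Vol}_4(\mathcal F)$.
\end{theorem}

\begin{theorem}\label{C}
For each $k\in\{1,\dots,g\}$ there is a nonempty open subset of $\mathcal T_g$ on which $N(T)\asymp T^{2k}$.
\end{theorem}

Thus the question of \cite{MP} has a negative answer, and the conjecture fails, in every genus. The trivial bound $T^{2g}$ is attained, and the exponent $4$ in Theorem \ref{A} is optimal. One case is not settled here. For a non-split metric outside the scope of Theorem \ref{B}, we prove in general only that $N(T)$ lies between multiples of $T^4$ and $T^{2g}$.

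\begin{question}
Is $N(T)$ asymptotic to a multiple of an even power of $T$ for every Finsler metric?
\end{question}

Theorem \ref{A} is proved in Sections \ref{vertex} and \ref{dichotomy}. The proof continues Massart's analysis of the ball near a rational direction \cite{Mt}. Theorem \ref{B} is proved in Section \ref{generic}, where we show that the minimizing multicurve depends piecewise linearly on its class. Genericity there comes from the work of Birman and Series \cite{BS} and of Bonahon \cite{Bo}. The examples of Section \ref{examples} use Thurston's horocyclic foliation \cite{Th}, and are close in spirit to the maps with prescribed stretch lamination of Farre, Landesberg and Minsky \cite{FLM}. The density of connected multicurves comes from a theorem of Delecroix, Goujard, Zograf and Zorich \cite{DGZZ1,DGZZ2}.

\section{Notations and preliminaries}
\subsection{Calibrations and minimizing measures}

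Let $B^*\subset H^1(M,\R)$ be the dual unit ball. For $c\in B^*$, the \emph{$c$-defect} of a class $h$ is $\|h\|-c(h)$, and that of a union of closed curves $\omega$ is $\ell(\omega)-c([\omega])$. Defects are nonnegative, and we say that $c$ \emph{calibrates} the objects of defect zero. Two classes are \emph{compatible} if $\|h+h'\|=\|h\|+\|h'\|$, that is, if some $c$ calibrates both.

Each $c\in\partial B^*$ has a \emph{calibration}: a $1$-Lipschitz function $u$ on the universal cover with $u(\theta p)=u(p)+c(\theta)$ for $\theta\in\pi_1M$. Let $\Lambda(u)\subset T^1M$ be the union of the complete geodesics along whose lifts $u$ grows at unit speed. A path with a corner is never shortest, so $\Lambda(u)$ is an oriented geodesic lamination. It depends upper semicontinuously on $u$ and on the metric.

A \emph{vertex} is a primitive class $\gamma\in H_\Z$ such that $\gamma/\|\gamma\|$ is an extreme point of $B$. We use the following facts, due to Mather \cite{Mr}, Massart \cite{Mt}, and Balacheff and Massart \cite{BM}. For Finsler metrics see \cite[\S\S1--2]{MP}, in particular Proposition 2.2 and Theorem 2.3.
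\begin{enumerate}[label=(F\arabic*)]
\item Each $h\in H_\Z$ is represented by a \emph{minimizing multicurve}: disjoint oriented simple closed geodesics with positive integer weights and total length $\|h\|$. We treat weights as parallel copies.
\item Each $h\in H$ is the class of a flow-invariant measure on $T^1M$ of mass $\|h\|$. If $c$ calibrates $h$, this measure is supported in $\Lambda(u)$ for every calibration $u$ of $c$. In particular, compatible classes are $\Int$-orthogonal.
\item If $h$ is proportional to an integer class, such a measure is supported on closed geodesics.
\item If $\gamma$ is a vertex and $\Int(\gamma,v)=0$, then $s\mapsto\|\gamma+sv\|$ is affine on some interval $[0,s_0]$ with $s_0>0$.
\end{enumerate}
By (F1) and (F3), vertices are simple, and every integer class is a positive combination of vertices whose norms add up to its own.

We also need a standard observation.
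\begin{enumerate}[label=(F\arabic*),resume]
\item If the support of an ergodic measure on $\Lambda(u)$ contains a closed leaf, it is that leaf.
\end{enumerate}
Indeed, the return map to a transversal of a closed leaf is monotone. So a nearby leaf is either closed, or spirals onto a closed leaf in the past or in the future and is then not recurrent.

\subsection{Arcs}

Let $\gamma$ be an oriented nonseparating simple closed curve and put $x(h)=\Int(\gamma,h)$. The components of a multicurve that cross $\gamma$ are cut by $\gamma$ into arcs. Closing an arc along $\gamma$ gives an integer class with $|x|\le1$. It is well defined modulo $\Z\gamma$, and we call it the \emph{type} of the arc.

\begin{lemma}\label{arcs}
Let a multicurve of class $h$ cross $\gamma$ at $n\ge1$ points, always positively. Label these points by $\Z/n\Z$ in their order along $\gamma$.
\begin{enumerate}[label=(\alph*)]
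\item An arc of type $a$ that starts at $p$ ends at $p+\Int(h,a)$.
\item For three arcs of types $a,a',a''$ we have $\Int(a'-a,a''-a)\in\{0,\pm1\}$. When this number is nonzero, its sign determines the cyclic order of the three starting points.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let the arc end at $p'$. Push it slightly in the direction of $\gamma$ and close it forward along $\gamma$. The resulting curve meets the multicurve at $p'+1,\dots,p$, so $\Int(a,h)\equiv p-p'$.

(b) Cut $M$ along $\gamma$ and collapse each boundary circle to a point. The three arcs form a theta graph. Its neighborhood is either planar, which gives $0$, or a one-holed torus, which gives $\pm1$ according to the cyclic order at the first vertex.
\end{proof}

\subsection{Oriented train tracks}

We refer to \cite{PH} for train tracks. The nonnegative weights on an oriented track $\tau$ form a cone $C(\tau)\subset H_1(\tau,\R)$, and its integer points are oriented multicurves. Call $\tau$ a \emph{basic track of genus $k$} if it is connected and recurrent, and its regular neighborhood has genus $k$ and one boundary component. Then $\dim C(\tau)=2k$. The appendix derives the following from \cite{DGZZ1,DGZZ2}.

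\begin{proposition}\label{count}
For a basic track $\tau$ of genus $k$ there is a bounded measurable function $p_\tau>0$ on $C(\tau)$ with the following property. If $\Omega\subset C(\tau)$ is bounded and Jordan measurable, then the number of integer points of $T\Omega$ whose multicurve is connected is $T^{2k}\int_\Omega p_\tau+o(T^{2k})$. For $k=2$, $p_\tau=40/\pi^4$.
\end{proposition}

\section{The stable norm near a vertex}\label{vertex}

Fix a vertex $\gamma$, and use the same letter for a minimizing geodesic in this class. Put $x=\Int(\gamma,\cdot)$, $F=\{c\in B^*:c(\gamma)=\|\gamma\|\}$, and
$$\varphi(h)=\max_{c\in F}c(h)=\lim_{m\to\infty}\bigl(\|h+m\gamma\|-m\|\gamma\|\bigr).$$
The function $\varphi$ is subadditive, $\varphi\le\|\cdot\|$, and $\varphi(h+s\gamma)=\varphi(h)+s\|\gamma\|$. A class $h$ is \emph{tight} at $c\in F$ if $c(h)=\varphi(h)$. The \emph{types of $c$} are the tight integer classes with $x=1$, taken modulo $\Z\gamma$. They form a set $Q(c)$.

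Cut a minimizing multicurve of $h\in H_\Z$ along $\gamma$ and close the arcs forward along $\gamma$. This gives integer classes $h_i$ with $|x(h_i)|\le1$ such that $\sum h_i=h+m\gamma$ and $\sum\|h_i\|\le\|h\|+m\|\gamma\|$ for some $m$. Hence, if $c(\gamma)=\|\gamma\|$,
\begin{equation}\label{cut}
c\in F\iff c(h)\le\varphi(h)\text{ for all }h\in H_\Z\text{ with }|x(h)|\le1 .
\end{equation}

By (F4) and extremality, $\varphi(v)+\varphi(-v)>0$ for $v\in\gamma^\perp\setminus\R\gamma$. So the restrictions to $\gamma^\perp$ of the elements of $F$ form a convex body $D$, with nonempty interior in the affine space $\{c(\gamma)=\|\gamma\|\}$. A point $c\in F$ lies over the interior of $D$ exactly when no $v\in\gamma^\perp\setminus\R\gamma$ is tight at $c$. If moreover $Q(c)\ne\emptyset$, we call $c$ a \emph{roof point}.

Fix $a_0\in H_\Z$ with $x(a_0)=1$. The points of $F$ over $\bar c\in D$ form a segment, parametrized by $c(a_0)\in[f^-(\bar c),f(\bar c)]$, where $f^-$ is convex and $f$ is concave. By \eqref{cut},
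$$f(\bar c)=\inf\{\varphi(a)-\bar c(a-a_0): a\in H_\Z,\ x(a)=1\}.$$
Since $\varphi(a)\ge\varphi(a-a_0)-\varphi(-a_0)$, only finitely many $a$ modulo $\gamma$ matter near an interior point of $D$. So $f$ is locally piecewise affine on the interior of $D$, and the roof points are the top ends of the segments over this interior.

We call $\gamma$ \emph{branched} if $f$ is not affine there, or equivalently if some roof point has at least two types. A branched vertex has \emph{ridge points}: roof points with at least two types, all on one line. For a branched vertex, the concave function $f-f^-\ge0$ is not identically zero, so it is positive on the interior of $D$. Therefore every roof point $c$ satisfies
\begin{equation}\label{strict}
c(h)<\varphi(h)\quad\text{whenever }x(h)\le0\text{ and }h\notin\R\gamma .
\end{equation}

\begin{lemma}\label{local}
Let $c$ be a roof point of a branched vertex $\gamma$. Let $K$ be the convex cone generated by $\R\gamma$ and $Q(c)$, and let $V=\spn K$. There are $\varepsilon>0$ and a neighborhood $U$ of $c$ in $H^1(M,\R)$ such that the following hold.
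\begin{enumerate}[label=(\alph*)]
\item Let $c'\in U\cap B^*$, and let $\omega$ be a minimizing multicurve of $c'$-defect at most $\varepsilon$. Then either all components of $\omega$ have class $\gamma$, or they all cross $\gamma$, always positively, and the types of all arcs lie in $Q(c)$.
\item Every class calibrated by $c'\in U\cap B^*$ lies in $K$. If $c'$ calibrates a vertex $\gamma'$, the classes that are tight at $c'$ with respect to $\gamma'$ lie in $V$.
\item A functional $c'\in U$ lies in $B^*$ as soon as $c'|_V$ has norm at most $1$.
\item Let $w$ range over a compact subset of the relative interior of $K$. As $s\to0^+$, the norm one functionals on $V$ that calibrate $\gamma+sw$ tend uniformly to $c|_V$.
\item Every face of $\conv Q(c)$ is $\conv Q(c')$ for some roof point $c'$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{strict}, on $\{|x|\le1\}$ the function $\varphi-c$ grows at least linearly in a norm of $H/\R\gamma$. So there is $\varepsilon>0$ with the following property. If $c''$ is near $c$ and $c''(\gamma)=\|\gamma\|$, then every $v\in H_\Z$ with $|x(v)|\le1$ and $\varphi(v)-c''(v)\le2\varepsilon$ lies in $\Z\gamma$ or in $Q(c)$. We take $2\varepsilon$ smaller than the norm of any nonzero integer class.

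(a) Let $c'$ be so close to $c$ that $\gamma$ has $c'$-defect at most $\varepsilon$, and put $c''=c'\|\gamma\|/c'(\gamma)$. Let $\eta$ be a component of $\omega$. If $\eta$ does not cross $\gamma$, let $v=[\eta]$. Otherwise let $v$ be the class of an arc of $\eta$, closed forward along less than one turn of $\gamma$. The rest of $\eta$ and the rest of $\gamma$ also form a closed curve, of nonnegative defect. So in both cases $v$ has $c'$-defect at most $2\varepsilon$. Then $c'(v)\ge0$, whence $\varphi(v)-c''(v)\le\|v\|-c'(v)\le2\varepsilon$. Thus $v$ lies in $\Z\gamma$ or in $Q(c)$.

An arc $\alpha$ cannot have $v\in\Z\gamma$, by Morse's exchange argument. Such an arc would be homologous, with fixed ends, to a geodesic path $\alpha'$ running along $\gamma$ or along its reverse. Replacing $\alpha$ by $\alpha'$ in $\eta$ creates a corner, so $\ell(\alpha')>\ell(\alpha)$. Replacing $\alpha'$ by $\alpha$ in a long multiple of $\pm\gamma$ gives the opposite inequality.

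So a component either crosses $\gamma$ as stated or has class $\gamma$. Disjoint components have zero intersection number, so the two kinds cannot occur together.

(b) By Dirichlet's theorem, for $h\in H$ there are $h_n\in H_\Z$ and reals $t_n\ge1$ with $h_n-t_nh\to0$. If $c'$ calibrates $h$, the defect of $h_n$ tends to $0$. By (a), $h_n\in K$ for large $n$, and so $h\in K$. If $h$ is tight with respect to $\gamma'$, apply the same argument to $h_n+m_n\gamma'$ with $m_n$ large.

(c) Suppose that $c'$ has norm $\rho>1$. Then $c'/\rho$ is near $c$ and calibrates some $h\ne0$. After shrinking $U$, (b) gives $h\in V$, although $c'(h)>\|h\|$.

(d) Let $c_n$ calibrate $\gamma+s_nw_n$, with $s_n\to0$, $w_n\to w$ and $c_n\to c_\infty$. Then $c_\infty$ calibrates $\gamma$, so $c_\infty\le\varphi=c$ on $K$. Also $s_nc_n(w_n)\ge\|\gamma+s_nw_n\|-\|\gamma\|\ge s_nc(w_n)$, so $c_\infty(w)\ge c(w)$. As $w$ is interior to $K$, we get $c_\infty=c|_V$.

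(e) Take a linear form $\xi$ with $\xi(\gamma)=0$ that is nonnegative on $Q(c)$ and vanishes there exactly on the face. By \eqref{cut} and the linear growth of $\varphi-c$, we can take $c'=c-r\xi$ for small $r>0$.
\end{proof}

The next lemma does not require $\gamma$ to be branched.

\begin{lemma}\label{disjoint}
Let $a$ be a type of a roof point $c^0$, and suppose that $a$ is also tight at $c\in F$. If $\mu$ is an ergodic measure calibrated by $c$ and $[\mu]\notin\R\gamma$, then $\Int(a,[\mu])=0$.
\end{lemma}
\begin{proof}
Note that $\Int(\gamma,[\mu])=0$ by (F2). Suppose that $\Int(a,[\mu])\ne0$. Then a minimizing multicurve $\omega_m$ of $a+m\gamma$ meets the projection of $\spt\mu$ to $M$. Let $\zeta$ be the geodesic through a limit of the tangent vectors of $\omega_m$ at such meeting points.

Let $u$ and $u^0$ be calibrations of $c$ and $c^0$. The defects of $\omega_m$ for both $c$ and $c^0$ tend to $0$, so $\zeta$ lies in $\Lambda(u)$ and in $\Lambda(u^0)$. Since $\Lambda(u)$ is a lamination, $\zeta\subset\spt\mu$. Hence the compact invariant set $\spt\mu\cap\Lambda(u^0)$ is nonempty, and carries an ergodic measure $\nu$.

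The class $[\nu]$ lies in $\gamma^\perp$ and is tight at $c^0$, so $[\nu]\in\R\gamma$. By (F3), $\nu$ is supported on a closed geodesic. By (F5), $\mu$ is supported on the same geodesic, so $[\mu]\in\R\gamma$, a contradiction.
\end{proof}

Let $c^0$ be a ridge point and let $a_1$ be an end of the segment $\conv Q(c^0)$. There is a unique $b\in H_\Z$, orthogonal to $\gamma$ and $a_1$, that reduces modulo $\gamma$ to the primitive vector pointing from $a_1$ along the segment. The linear form
$$t=\Int(\,\cdot\,,b)$$
vanishes on $\spn(\gamma,a_1,b)$. The \emph{end of the ridge} is the last point $c^*=c^0+r_*t$ of the ray $c^0+\R_{\ge0}t$ that lies in $B^*$.

\begin{lemma}\label{end}
The point $c^*$ is a roof point. On $Q(c^*)$ the form $t$ is nonnegative, is not identically zero, and vanishes exactly on $Q(c^0)$.
\end{lemma}
\begin{proof}
We have $r_*>0$ by Lemma \ref{local}(c), and $\varphi-c^0=(\varphi-c^*)+r_*t$. Suppose that $v\in\gamma^\perp\setminus\R\gamma$ is tight at $c^*$. It is not tight at $c^0$, so $t(v)>0$. By (F4), $c^*$ calibrates $v+m\gamma$ for large $m$. So $c^*$ calibrates an ergodic measure $\mu$ with $t([\mu])>0$. But Lemma \ref{disjoint}, applied to two types of $c^0$, gives $\Int(b,[\mu])=0$. This contradiction shows that $c^*$ is a roof point.

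The identity above shows that $t\ge0$ on $Q(c^*)$, with equality exactly on $Q(c^0)$. If $t$ vanished on $Q(c^*)$, Lemma \ref{local}(c) at $c^*$ would contradict the maximality of $r_*$.
\end{proof}

\section{Quadratic or quartic growth}\label{dichotomy}

Theorem \ref{A} follows from the three propositions of this section. In case (i), the asymptotic formula is the usual count of primitive lattice points in a convex set.

\subsection{When no vertex is branched}

\begin{proposition}\label{split}
The stable norm splits if and only if no vertex is branched. In that case the simple classes are the primitive vectors of the planes $P_i$.
\end{proposition}
\begin{proof}
A vertex $\gamma$ is unbranched if and only if some $a=a(\gamma)\in H_\Z$ with $x(a)=1$ is tight at the top of every segment over $D$. This means that
\begin{equation}\label{affine}
\varphi_\gamma(a+v)=\varphi_\gamma(a)+\varphi_\gamma(v)\qquad(v\in\gamma^\perp).
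\end{equation}
If the norm splits, each vertex lies in some $P_i$, and \eqref{affine} holds with $a\in P_i$. Conversely, assume that no vertex is branched, and put $P(\gamma)=\spn(\gamma,a(\gamma))$. This is a unimodular symplectic plane.

\emph{Step 1: an integer class is compatible with $\gamma$ if and only if it lies in $P(\gamma)^\perp+\Z_{\ge0}\gamma$.}
A minimizing closed geodesic compatible with $\gamma$ is calibrated by the top of some segment over $D$. By Lemma \ref{disjoint}, its class is $\gamma$ or lies in $P(\gamma)^\perp$. With (F1), this proves the direct implication.

Now let $v\in P(\gamma)^\perp$ be an integer class. By (F4), $v+m\gamma$ is compatible with $\gamma$ for large $m$. So its minimizing multicurve has $m$ components of class $\gamma$, and the others add up to $v$. Hence $\|v+m\gamma\|=\|v\|+m\|\gamma\|$, which proves the converse.

It follows that $\varphi_\gamma=\|\cdot\|$ on $P(\gamma)^\perp$. Also, the integer classes in $P(\gamma)^\perp$ are exactly those compatible with both $\gamma$ and $-\gamma$.

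\emph{Step 2: if $\gamma\ne\beta$ are compatible vertices, then $P(\gamma)\perp P(\beta)$.}
By Step 1, $\beta\in P(\gamma)^\perp$ and $\gamma\in P(\beta)^\perp$. Choose an integer class $e\in P(\gamma)^\perp$ with $\Int(\beta,e)=1$. After adding a multiple of $\beta$ to it, we have $e=a(\beta)+v$ with $v\in P(\beta)^\perp$. All the classes $e+m\beta$ are compatible with $\pm\gamma$, so $\varphi_\beta(e\pm\gamma)=\varphi_\beta(e)+\|\gamma\|$. By \eqref{affine} at $\beta$, this reads $\|v\pm\gamma\|=\|v\|+\|\gamma\|$. Thus $v\in P(\gamma)^\perp$, and so $a(\beta)\in P(\gamma)^\perp$.

\emph{Step 3: the splitting.}
Let $p\in P(\gamma)$, and let $v\in P(\gamma)^\perp$ be an integer class. Write $v=\sum\lambda_i\beta_i$ with distinct vertices $\beta_i$, with $\lambda_i>0$, and with $\|v\|=\sum\lambda_i\|\beta_i\|$. The $\beta_i$ are compatible with $\pm\gamma$ and with each other. By Step 2, $p+\sum_{i\ge2}\lambda_i\beta_i$ lies in $P(\beta_1)^\perp$, so it is compatible with $\beta_1$. Induction gives $\|p+v\|=\|p\|+\|v\|$.

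So $H$ is the $\ell^1$-sum of $P(\gamma)$ and $P(\gamma)^\perp$, for every vertex $\gamma$. Choose vertices $\gamma_1,\dots,\gamma_g$ in turn, with $\gamma_{i+1}$ orthogonal to $P(\gamma_1),\dots,P(\gamma_i)$. By Step 2, the planes $P_i=P(\gamma_i)$ give a splitting.

A primitive vector $\gamma\in P_i$ is a positive combination of vertices that lie in $P_i$ and are orthogonal to $\gamma$. So it is a vertex, hence simple, and $P(\gamma)=P_i$ by Step 1. Finally, let $\eta=\sum p_j$ be simple, with $p_i\ne0$. Then $\eta$ is compatible with the vertex $\gamma$ on the ray of $p_i$, and $\eta\notin P(\gamma)^\perp$. By the first paragraph of Step 1, $\eta=\gamma$.
\end{proof}

\subsection{Triangles give quartic growth}

With the notation of Lemma \ref{end}, call a ridge \emph{triangular} if no two distinct types of $c^*$ with $t=1$ differ by a multiple of $b$.

\begin{proposition}\label{triangle}
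If some vertex has a triangular ridge, then alternative (ii) of Theorem \ref{A} holds.
\end{proposition}
\begin{proof}
By Lemmas \ref{end} and \ref{local}(e), there is a roof point $c$ such that $\conv Q(c)$ is a two-dimensional face of $\conv Q(c^*)$ with edge $\conv Q(c^0)$. The associated space $V$ has dimension $4$, and $Q(c)$ has at most one element with $t=1$.

Let $O$ be a small open disc close to $a_1+b/2$, with closure in the interior of this polygon. Let $\Omega\subset V$ be the open cone of classes $h$ close to the ray of $\gamma$ such that $x(h)>0$ and $h/x(h)\in O$ modulo $\gamma$. By Lemma \ref{local}(c,d), every integer $h\in\Omega$ is calibrated by a functional in $U\cap B^*$. So a minimizing multicurve $\omega$ of $h$ is cut by $\gamma$ into $x(h)$ arcs, with types in $Q(c)$ whose average lies in $O$.

If $O$ is close enough to $a_1+b/2$, these types include $a_1$, some $a_1+jb$ with $j\ge1$, and some $q$ with $t(q)\ge1$. For every such choice, Lemma \ref{arcs}(b) gives $j\,t(q)=1$. So exactly three types occur: $a_1$, $a_2=a_1+b$, and the unique $a_3\in Q(c)$ with $t(a_3)=1$. The classes $\gamma,a_1,a_2,a_3$ span a unimodular lattice, so they form a basis of $V\cap H_\Z$.

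By Lemma \ref{arcs}(b), the starting points of the arcs of each type are consecutive on $\gamma$, and the three blocks come in a fixed cyclic order. Their sizes are the coordinates of $h$ on $a_1,a_2,a_3$. By Lemma \ref{arcs}(a), the $i$-th block is translated by $\Int(h,a_i)$. These data determine the number of components of $\omega$.

Now let $\tau$ be the basic track of genus two made of a closed curve $\gamma'$ and three branches from its left side to its right side. Label their types so that $\Int(a_2'-a_1',a_3'-a_1')=\Int(a_2-a_1,a_3-a_1)$. After adding multiples of $\gamma'$ to $a_2'$ and $a_3'$, the assignment $\gamma\mapsto\gamma'$, $a_i\mapsto a_i'$ is a symplectic isomorphism $V\cap H_\Z\to H_1(\tau,\Z)$. It maps $\Omega$ into $C(\tau)$, provided $\Omega$ is close enough to the ray of $\gamma$.

The previous paragraph applies equally to multicurves carried by $\tau$. So $\omega$ is connected if and only if the corresponding multicurve on $\tau$ is. By Proposition \ref{count}, simple classes have positive density in every open subcone of $\Omega$. Both claims of (ii) follow.
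\end{proof}

\subsection{Finding a triangle}

A given ridge need not be triangular. We obtain one that is by moving to a nearby vertex.

\begin{proposition}\label{find}
If some vertex is branched, then some vertex has a triangular ridge.
\end{proposition}
\begin{proof}
Let $c^0$ be a ridge point of $\gamma$, with $a_1,b,t,c^*$ as above. Put $a_2=a_1+b$ and $V=\spn(\gamma,a_1,b)$. Let $U^*$ be an open convex neighborhood of $c^*$ as in Lemma \ref{local}. All points of the segment $[c^0,c^*)$ are ridge points with the same types, so we may assume that $c^0\in U^*$. For a large integer $m$, fixed below, set
$$\gamma_1=a_1+m\gamma,\qquad\gamma_2=\gamma_1+b,\qquad\text{so that }\Int(\gamma_1,\gamma_2)=0 .$$

\emph{Step 1: $\gamma_1$ is a vertex, compatible with $\gamma_2$.}
By Lemma \ref{local}(c,d) at $c^0$, the class $h=\gamma_1+\gamma_2$ is calibrated by some $c'$ close to $c^0$. Its minimizing multicurve has two arcs, whose types lie in $Q(c^0)$ and add up to $a_1+a_2$. So these types are $a_1$ and $a_2$. As $\Int(h,a_i)$ is even, each arc closes up by Lemma \ref{arcs}(a). The resulting component has class $a_i$ modulo $\gamma$ and is orthogonal to $h$, so its class is $\gamma_i$. Thus $c'$ calibrates $\gamma_1$ and $\gamma_2$.

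Write $\gamma_1$ as a positive combination of vertices calibrated by $c'$. By Lemma \ref{local}(b), they lie in the cone $K$ of $c^0$. Since $a_1$ is an end of $Q(c^0)$, they lie in $\spn(\gamma,a_1)$. They are orthogonal to $\gamma_1$, so they equal $\gamma_1$.

\emph{Step 2: ridge points of $\gamma_1$.}
Let $\sigma\le\|\gamma_2\|$ be close to $\|\gamma_2\|$. Among the norm one functionals on $V$ with values $\|\gamma_1\|$ on $\gamma_1$ and $\sigma$ on $\gamma_2$, let $c_\sigma$ be the one that is largest on $-\gamma$. Note that $\Int(\gamma_1,-\gamma)=1$. Extend $c_\sigma$ to $H$ so that it agrees with $c^0$ on a fixed complement of $V$.

The functional $c_\sigma$ is continuous in $\sigma$, and calibrates $\gamma_1+\gamma_2$ when $\sigma=\|\gamma_2\|$. By Lemma \ref{local}(d), it is as close to $c^0$ as we wish if $m$ is large and then $\sigma$ is close to $\|\gamma_2\|$. By Lemma \ref{local}(b,c), $c_\sigma\in B^*$, and its tight classes with respect to $\gamma_1$ lie in $V$. Now $V\cap\gamma_1^\perp=\spn(\gamma_1,\gamma_2)$. So for $\sigma<\|\gamma_2\|$, $c_\sigma$ is a roof point of $\gamma_1$, with types on the line $-\gamma+\Z b$.

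Suppose that $c_\sigma$ had a single type for all $\sigma$ in an interval $(\sigma_0,\|\gamma_2\|)$. This type $a$ would be constant. It would remain tight at $\sigma=\|\gamma_2\|$, where $\gamma_2$ is calibrated. Since $\Int(a,\gamma_2)=\Int(a,\gamma_1)=-1$, this contradicts Lemma \ref{disjoint}.

Hence $c_\sigma$ is a ridge point of $\gamma_1$ for a set of values of $\sigma$ accumulating at $\|\gamma_2\|$. These ridges have the same $b$ and $t$ as before. Let $c^*_\sigma$ be their ends. As $B^*$ is closed and $c_\sigma$ is close to $c^0$, the point $c_\sigma^*$ is close to the segment $[c^0,c^*]$. We fix $m$, and restrict $\sigma$, so that $c_\sigma^*\in U^*$.

\emph{Step 3: all but finitely many of these ridges are triangular.}
Let $p$ be a type of $c^*_\sigma$ with respect to $\gamma_1$, with $t(p)=1$. The $c^*_\sigma$-defect of $h=p+l\gamma_1$ tends to $0$ as $l\to\infty$. Apply Lemma \ref{local}(a) at $c^*$. For large $l$, a minimizing multicurve of $h$ is cut by $\gamma$ into arcs with types in $Q(c^*)$. Exactly one arc, of type $q$ say, has $t=1$. The others have types $a_1+jb$ with $j\ge0$, and the sum of these $j$ is bounded as $l\to\infty$. So the type $a_1$ occurs, and Lemma \ref{arcs}(b) forces $j\le1$.

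The type $a_2$ does not occur. Indeed,
$$\Int(h,\gamma_2)=\Int(h,\gamma_1)+t(h)=-1+1=0,$$
so by Lemma \ref{arcs}(a) an arc of type $a_2$ would close up into a component of class $\gamma_2$. The defect $\|\gamma_2\|-\sigma$ of that component is positive and independent of $l$, which is impossible for large $l$.

Therefore $p\in q+\spn(\gamma,a_1)$. Since $\Int(\gamma_1,p)=1$, the type $q\in Q(c^*)$ determines $p$ modulo $\gamma_1$. So $p$ belongs to a finite set that does not depend on $\sigma$. If two members $p$ and $p+jb$ of this set, with $j\ne0$, are tight at $c_\sigma^*$, then
$$j\,(\sigma-\|\gamma_1\|)=j\,c_\sigma^*(b)=\varphi_{\gamma_1}(p+jb)-\varphi_{\gamma_1}(p).$$
This holds for only finitely many $\sigma$. All the other ridges of Step 2 are triangular.
\end{proof}

\section{Generic hyperbolic surfaces}\label{generic}

Call $X\in\mathcal T_g$ \emph{resonant} if it has a calibration $u$ such that $\Lambda(u)$ separates $X$. Let $\mathcal R$ be the set of resonant surfaces. We realize the points of $\mathcal T_g$ near a given one by a continuous family of smooth metrics on $M$.

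\subsection{Resonance is rare}

\begin{proposition}\label{rare}
The Hausdorff dimension of $\mathcal R$ is at most $6g-7$.
\end{proposition}
\begin{proof}
Let $\Lambda=\Lambda(u)$ separate $X_0$, and let $R$ be a complementary region. Its boundary consists of finitely many leaves $e$. Put $\epsilon(e)=1$ if $R$ lies to the left of $e$, and $\epsilon(e)=-1$ if it lies to the right. A leaf with $R$ on both sides is listed twice. The two sides of a spike of $R$ have opposite signs.

For any $X\in\mathcal T_g$, straighten $\Lambda$ in $X$, truncate the spikes of $R$ along horocycles, and set
$$r(X)=\sum_e\epsilon(e)\,\ell_X(e).$$
This does not depend on the horocycles. It is a metric residue in the sense of \cite{CF}. The increments of $u$ around the truncated boundary of $R$ add up to zero, and the horocyclic arcs can be taken arbitrarily short. So $r(X_0)=0$.

\emph{The function $r$ is not identically zero.}
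Complete $\Lambda$ to a maximal lamination. For a transverse arc $I$, let $\alpha(I)$ be the sum, over the components of $I\cap R$, of the signs $\epsilon(e)$ at their ends on boundary leaves. Components deep in a spike contribute $0$, so the sum is finite. It defines a transverse cocycle $\alpha$. A short arc $I$ crosses $\Lambda$ always in the same direction, so $\alpha(I)=\pm1$ if exactly one end of $I$ lies in $R$. Such arcs exist because $\Lambda$ separates. Hence $\alpha\ne0$.

Take a train track neighborhood with horocyclic ties. The length $\ell_X(\alpha)$ is the sum over branches of weight times length, and this sum is $r(X)$. Bonahon \cite[Theorem A and \S3]{Bo} proved that $\ell_X(\alpha)$ is the Thurston pairing of $\alpha$ with the shearing cocycle of $X$. This pairing is nondegenerate, and the shearing cocycles fill an open set. So $r\not\equiv0$.

\emph{The possible functions $r$ form a zero-dimensional family.}
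Lift each spike of $R$, and let $\xi=(\xi_1,\dots,\xi_s)\in(\partial\pi_1M)^s$ be the ideal vertices. Let $\rho_X$ be the holonomy, lifted to $SL_2(\R)$, and let $v_X(\xi_i)\in\R^2$ represent the point $\xi_i$. A noncompact side has truncated length
$$2\log\bigl|\det\bigl(v_X(\xi_i),\rho_X(\theta)v_X(\xi_j)\bigr)\bigr|$$
for some $i,j$ and some $\theta\in\pi_1M$. Thus $r(X)=G(X,\xi)$, where $G$ is one of countably many explicit expressions.

Limit sets move holomorphically over quasi-Fuchsian space. By the $\lambda$-lemma \cite{MSS}, $G$ extends holomorphically in $X$ and is locally uniformly H\"older in $\xi$. By Cauchy's estimates, all its derivatives in $X$ are also locally H\"older in $\xi$.

Each $\xi_i$ lies in the set $S$ of endpoints of lifts of simple geodesics. Birman and Series \cite{BS} showed that the lifts meeting a given compact set have their endpoints covered, for each $n$, by polynomially many arcs of length exponentially small in $n$. So $S^s$ is a countable union of sets of upper box dimension zero.

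Since $G(\cdot,\xi)$ is analytic, nonzero, and vanishes at $X_0$, some partial derivative $G'$ of $G$ in $X$ (possibly $G$ itself) vanishes at $(X_0,\xi)$ and has nonzero gradient there. Near that point, the equation $G'=0$ gives one coordinate of $X$ as a function that is Lipschitz in the other $6g-7$ coordinates and H\"older in $\xi$. Letting $\xi$ range over $S^s$, we obtain a set of Hausdorff dimension at most $6g-7$. Countably many such sets cover $\mathcal R$.
\end{proof}

\subsection{Minimizers are piecewise linear}

If the complement of an oriented track $\tau\subset M$ is connected, then $H_1(\tau,\Z)\to H_\Z$ is injective with torsion-free cokernel. We then regard $C(\tau)$ as a cone in $H$. Each $h\in C(\tau)$ determines an oriented measured lamination $\lambda_\tau(h)$ of class $h$.

\begin{proposition}\label{fan}
Every $X\notin\mathcal R$ has a neighborhood $W_0$ disjoint from $\mathcal R$ on which each integer class has a unique minimizing multicurve. Moreover, $H$ is covered by finitely many closed polyhedral cones $K$ with nonempty interior, each contained in $C(\tau_K)$ for an oriented recurrent track $\tau_K$ with connected complement, such that
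$$\ell_{X'}(\lambda_{\tau_K}(h))=\|h\|_{X'}\qquad(h\in K,\ X'\in W_0).$$
\end{proposition}
\begin{proof}
For each calibration $u$ on $X$, choose a thin train track neighborhood of $\Lambda(u)$, with connected complement and area less than $\pi$. The track inherits an orientation. By upper semicontinuity, it carries $\Lambda(u')$ with its orientation for all $(X',u')$ near $(X,u)$. Such a $\Lambda(u')$ does not separate, since each of its complementary regions has area at least $\pi$ and so meets the complement of the neighborhood.

Calibrations modulo constants form a compact family. So there are a connected neighborhood $W_0$ of $X$, disjoint from $\mathcal R$, and tracks $\tau_1,\dots,\tau_n$ with connected complements, such that every $\Lambda(u')$ on every $X'\in W_0$ is carried by one of them. From now on only measured laminations matter, so we replace each track by its largest recurrent subtrack. Write $C_j=C(\tau_j)$ and $\lambda_j=\lambda_{\tau_j}$.

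Two oriented measured laminations of class $h$ and length $\|h\|_{X'}$ lie in a common $\Lambda(u')$. They are therefore carried by a common $\tau_j$, and both equal $\lambda_j(h)$. This proves uniqueness, for real classes as well as integer ones.

A measured lamination is determined by its intersection numbers with finitely many curves, and these numbers are piecewise linear in the weights on a track. So the set $Z_{ij}\subset C_i\cap C_j$ where $\lambda_i$ and $\lambda_j$ agree as unoriented laminations is a finite union of polyhedral cones. Choose finitely many linear hyperplanes such that all the $C_j$ and $Z_{ij}$ are unions of cells of the arrangement. Let $K^\circ$ be an open chamber. The sets
$$E_j=\{(X',h)\in W_0\times K^\circ: h\in C_j,\ \ell_{X'}(\lambda_j(h))=\|h\|_{X'}\}$$
are closed in $W_0\times K^\circ$ and cover it. If $E_i$ meets $E_j$, then $K^\circ$ meets $Z_{ij}$ by uniqueness. Then $K^\circ\subset Z_{ij}$, so $E_i=E_j$. By connectedness, one $E_j$ is all of $W_0\times K^\circ$. We let $K$ be the closure of $K^\circ$, put $\tau_K=\tau_j$, and conclude by continuity.
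\end{proof}

\subsection{Proof of Theorem \ref{B}}

Proposition \ref{fan} shows that $\mathcal R$ is closed and proves (i).

Fix one of the cones $K$, and let $\tau^1,\dots,\tau^r$ be the components of $\tau_K$. Since $K$ has nonempty interior, $H$ is the direct sum of the spaces $H^a=H_1(\tau^a,\R)$. These are pairwise orthogonal, hence symplectic. So the neighborhood of $\tau^a$ has only one boundary component, and $\tau^a$ is a basic track of some genus $k_a$.

Let $K^a\subset C(\tau^a)$ be the projection of $K$ to $H^a$. It is a polyhedral cone of dimension $2k_a$. A part of a calibrated lamination is calibrated, so $\lambda_{\tau^a}(h)$ is the minimizer of $h$ for every $h\in K^a$. Conversely, a connected minimizer with class in $K$ is carried by a single $\tau^a$, so its class lies in $K^a$. Thus the simple classes are exactly the integer points of the finitely many cones $K^a$ whose multicurve on $\tau^a$ is connected.

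Let $k$ be the largest of all the $k_a$. Subdivide the cones of dimension $2k$ into polyhedral cones $L$ that overlap only in lower dimension. Each $L$ lies in the cone of a basic track $\tau_L$ of genus $k$. The overlaps and the cones of smaller dimension contain $O(T^{2k-1})$ integer points of norm at most $T$. By Proposition \ref{count},
$$N(T)\sim A(X')\,T^{2k},\qquad A(X')=\sum_L\int_{L\cap B_{X'}}p_{\tau_L}>0 .$$
The cones and tracks do not depend on $X'\in W_0$, and the ball $B_{X'}$ varies continuously. This proves (ii).

Proposition \ref{count} also shows that $\mathcal F$ is the union of the sets $K^a\cap B$, which gives the formula for $k=2$. Finally, by Theorem \ref{C} the closed set $\mathcal R$ disconnects $\mathcal T_g$, so its dimension is at least $6g-7$. The reverse inequality is Proposition \ref{rare}. \qed

\section{Every even exponent occurs}\label{examples}

We prove Theorem \ref{C}, without using Section \ref{generic}. Fix $k$ and put $n=4k-2$.

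\subsection{A surface and a calibration}

If $k=g$, let $\Pi$ be the regular ideal $n$-gon. If $k<g$, let $\Pi$ be the hyperbolic crown with $n$ spikes, dihedral symmetry, and a short closed boundary geodesic $\delta$. Each infinite side of $\Pi$ has a midpoint, fixed by a reflection. In each spike, take the horoball sector bounded by the horocycle through the midpoints of its two sides. These sectors meet only at the midpoints, and they avoid $\delta$ when $\delta$ is short.

Define a function on $\Pi$ to be $0$ outside the sectors, and to be alternately plus and minus the distance to the bounding horocycle inside them. It is $1$-Lipschitz, and restricts to signed arclength on each infinite side.

Glue opposite sides of $\Pi$, each with a left shear of $1$ between the midpoints. As $n/2$ is odd, spikes are matched with spikes of the same sign. So the differential of our function descends to a closed $1$-form. The glued surface has genus $k-1$ and two ends, one for each sign. Its completion adds to each end a closed geodesic of length $2k-1$, onto which the $2k-1$ glued sides spiral.

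Near each of these two geodesics, the form is locally the differential of a Busemann function, and it restricts to arclength on the geodesic. By Stokes' theorem, its periods on them are opposite for the boundary orientations. So we can glue them into one geodesic $\gamma$, across which the form extends as a closed form. We obtain a surface $Y$ of genus $k$.

If $k=g$, let $X=Y$. Otherwise attach along $\delta$ a surface of genus $g-k$ that is cut by short separating geodesics into one-holed tori and at most one planar piece, and extend the form by zero. The form is the differential of a calibration $u$ of a class $c\in\partial B^*$.

The lamination $\Lambda=\Lambda(u)$ consists of $\gamma$ and the $2k-1$ glued sides, each of which is asymptotic to $\gamma$ at both ends. Indeed, any other leaf would have to stay in one sector and be orthogonal to its horocycles, whereas such a geodesic runs into the region where the form vanishes. The lamination $\Lambda$ is carried by a basic track $\tau$ of genus $k$, which is a spine of $Y$ when $k<g$ and has a disc as complement when $k=g$. Put $V=H_1(\tau,\R)\subset H$. The class $c$ vanishes on $V^\perp$.

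Every calibration $u'$ of $c$ satisfies $\Lambda(u')\subset\Lambda$. To see this, note that $w=u'-u$ is a continuous function on $X$, nonincreasing along the leaves of $\Lambda$. So it is constant on $\gamma$, and then on all of $\Lambda$; we may assume that it is zero there. Along a leaf of $\Lambda(u')$ the function $w$ is nondecreasing. So it is constant on each of the two limit sets of the leaf, and these sets therefore lie in $\Lambda$. Thus $w=0$ on the leaf, and the leaf lies in $\Lambda$.

By compactness and upper semicontinuity, there is an open neighborhood $\mathcal W$ of $(X,c)$ such that, for $(X',c')\in\mathcal W$ with $c'$ of norm one, every multicurve calibrated by $c'$ is carried by $\tau$.

\subsection{Counting on nearby surfaces}

Minimizing geodesics do not cross sufficiently short separating geodesics \cite[Lemma 2.8]{MP}. So for $X'$ near $X$, every simple class lies in $V$ or in the homology of one of the tori. This gives $N(T)=O(T^{2k})$. It also shows that $H$ is the $\ell^1$-sum of $V$ and $V^\perp$. Hence each $h\in V$ is calibrated by a functional in $B^*$ that vanishes on $V^\perp$; call such a functional \emph{adapted} to $h$.

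Let $a_1,\dots,a_{2k-1}$ represent the types of the glued sides. Together with $\gamma$ they span $V$. Closing up long pieces of these leaves shows that the $c$-defect of $a_i+m\gamma$ tends to $0$ as $m\to\infty$. On $X$, let $c_m$ be adapted to $h_m=m\gamma+\sum a_i$, and let $c'$ be a limit of the $c_m$. Then $c'$ calibrates $\gamma$, so $c'(a_i)\le c(a_i)$ for each $i$. On the other hand,
$$c_m\Bigl(\sum a_i\Bigr)\ge\|h_m\|-m\|\gamma\|\ge c\Bigl(\sum a_i\Bigr).$$
So $c'=c$.

We can therefore fix $m$ such that $(X,c')\in\mathcal W$ for all $c'$ adapted to $h_m$. By compactness, the same holds with $X$ replaced by any nearby $X'$, and $h_m$ by any $h$ in an open cone $\Omega\subset V$ around $h_m$. The minimizing multicurve of each integer class in $\Omega$ is then the multicurve carried by $\tau$ in that class. Proposition \ref{count} gives $N(T)\ge CT^{2k}$ on $X'$ for large $T$. \qed

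\appendix
\section{Counting connected multicurves}

The theorem we use is proved in \cite{DGZZ1} and stated for interval exchanges in \cite[\S1]{DGZZ2}. Let $\pi$ be an irreducible permutation of $d$ intervals, and let $\mathcal H$ be the component of a stratum of Abelian differentials that contains its suspensions. Let $\Omega$ be a relatively compact open box in $\R_{>0}^d$. Then the number of integer length vectors in $T\Omega$ whose interval exchange has exactly one band of periodic orbits is asymptotic to $P_1(\mathcal H)\operatorname{Vol}(\Omega)T^d$. Here $P_1(\mathcal H)>0$ is the proportion of the Masur--Veech volume of $\mathcal H$ contributed by one-cylinder surfaces. For $\mathcal H(2)$ it equals $4/9$ \cite{Zo}.

\begin{proof}[Proof of Proposition \ref{count}]
Positive weights on $\tau$ define an oriented measured foliation of a closed surface of genus $k$, with a single singular or marked point. Outside a countable union of hyperplanes, this foliation has no saddle connection and is minimal. Its first return map to a suitable segment of a tie, with ends on separatrices, is then an exchange of $2k$ intervals, whose suspensions lie in a component $\mathcal H$ of $\mathcal H(2k-2)$. The lengths of the intervals are the coordinates of the weights in a basis of $H_1(\tau,\Z)$. The basis and the permutation stay the same on an open cone of nearby weights.

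In this cone, an integer point has one band exactly when it is a positive integer multiple of a point whose multicurve is connected. By M\"obius inversion, the connected points have density $P_1(\mathcal H)/\zeta(2k)$ in every box. Let $p_\tau$ take this value on the cone. These cones cover $C(\tau)$ up to a null set, and $p_\tau$ takes finitely many values. A bounded Jordan measurable set is a finite disjoint union of boxes in such cones, up to a Jordan measurable set of arbitrarily small volume, and the count follows. For $k=2$ the density is $\frac49\cdot\frac{90}{\pi^4}=\frac{40}{\pi^4}$.
\end{proof}

\end{document}
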